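\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks]{hyperref}

\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\A{\mathcal A}
\newcommand\p{\partial}
\newcommand\SL{\mathrm{SL}}
\newcommand\GL{\mathrm{GL}}
\newcommand\tors{\mathrm{tors}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}
\newcommand\defin[1]{\textbf{#1}}

\newtheorem{introth}{Theorem}
\renewcommand{\theintroth}{\Alph{introth}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem*{definitionintro}{Definition}
\numberwithin{equation}{section}

\title{Homology torsion growth without rebuilding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorems of Abert, Bergeron, Fraczyk and Gaboriau on the growth of torsion and of mod $p$ homology in $\SL_d(\Z)$, other arithmetic lattices, mapping class groups and Artin groups. For $\SL_d(\Z)$ the proof also gives a power saving for all finite index subgroups, and a better exponent for principal congruence subgroups in degrees below $d-2$.

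The tool is a coefficient ring: sequences of integer matrices of polynomial norm, modulo those of small rank. Vanishing of homology with these coefficients bounds the torsion, and the vanishing itself follows from the standard spectral sequences.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Gamma$ be a group and $(\Gamma_n)$ a sequence of finite index subgroups. A familiar way to show that the Betti numbers of $\Gamma_n$ are small compared to the index is to let $\Gamma$ act on a highly connected complex, check the claim for the stabilizers, and run a spectral sequence. For the torsion subgroup $H_j(\Gamma_n,\Z)_\tors$ this breaks down, because a single differential $\Z\to\Z$ can create any amount of torsion.

Abert, Bergeron, Fraczyk and Gaboriau \cite{ABFG} overcame the difficulty by \defin{effective rebuilding}. They construct a small classifying space for each $\Gamma_n$, and follow the norms of all maps and homotopies through each gluing. Okun and Schreve \cite{OS} simplified the gluing by means of mapping cylinders. Li, L\"oh, Moraschini, Sauer and Uschold \cite{LLMSU} gave an algebraic proof for residual chains, based on explicit homotopy retractions of iterated mapping cones.

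In this paper we show that the familiar argument does work for torsion, once it is run with suitable coefficients. No small model has to be built, and no homotopy has to be glued.

\subsection{Main results}

Throughout, $K$ is an arbitrary field, and no constant depends on $K$.

\begin{introth}\label{TA}
Let $\Gamma=\SL_d(\Z)$ with $d\ge3$, and put $\varepsilon=1/(54d^4)$. There is a constant $c=c(d)$ such that, for every proper finite index subgroup $\Lambda$ and every $j\le d-2$,
\[
\frac{\dim_K H_j(\Lambda,K)}{[\Gamma:\Lambda]}\le \frac{c}{[\Gamma:\Lambda]^{\varepsilon}}
\quad\text{and}\quad
\frac{\log|H_j(\Lambda,\Z)_\tors|}{[\Gamma:\Lambda]}\le \frac{c\log[\Gamma:\Lambda]}{[\Gamma:\Lambda]^{\varepsilon}}.
\]
In particular, both ratios tend to $0$ along any sequence of pairwise distinct finite index subgroups.
\end{introth}

The last assertion is Theorem A of \cite{ABFG} together with the first half of Theorem C there. The exponent is much better for the principal congruence subgroups $\Gamma(N)=\ker(\SL_d(\Z)\to\SL_d(\Z/N\Z))$.

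\begin{introth}\label{TB}
Let $\Gamma=\SL_d(\Z)$ with $d\geq 3$, let $0\le j\le d-2$, and put
\[
m_j=(d-1)+(d-2)+\dots+(j+1).
\]
There is a constant $c=c(d)$ such that, for all $N\ge2$,
\[
\frac{\dim_K H_j(\Gamma(N),K)}{[\Gamma:\Gamma(N)]}\le \frac{c}{N^{m_j}}
\quad\text{and}\quad
\frac{\log|H_j(\Gamma(N),\Z)_\tors|}{[\Gamma:\Gamma(N)]}\le \frac{c\log N}{N^{m_j}}.
\]
\end{introth}

Theorem B of \cite{ABFG} and the second half of Theorem C there give these bounds with $d-1$ in place of $m_j$. The two exponents agree for $j=d-2$. Theorem~\ref{T:arith} below is the version for all semi-simple groups over $\Q$.

A sequence $(\Gamma_n)$ of finite index subgroups is a \defin{Farber sequence} if, for each $\gamma\ne1$, the proportion of points of $\Gamma/\Gamma_n$ fixed by $\gamma$ tends to $0$. A space is \defin{$k$-acyclic} ($k\ge-1$) if it is non-empty and its reduced integral homology vanishes in degrees $\le k$.

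\begin{introth}\label{TC}
Let $\Gamma$ and $\alpha\ge0$ be as in one of the following cases.
\begin{enumerate}
\item $\Gamma$ is an arithmetic subgroup of $\mathbf G(\Q)$, where $\mathbf G$ is a connected semi-simple $\Q$-group of $\Q$-rank $\alpha+1$.
\item $\Gamma$ is the mapping class group of an orientable surface of genus $g>0$ with $b$ boundary components, where $\alpha=2g-2$ if $b=0$ and $\alpha=2g-3+b$ if $b>0$.
\item $\Gamma$ is a finitely generated Artin group that satisfies the $K(\pi,1)$ conjecture and has $(\alpha-1)$-acyclic nerve.
\end{enumerate}
Then for every Farber sequence $(\Gamma_n)$ and every $j\le\alpha$,
\begin{equation}\label{E:vanish}
\frac{\dim_K H_j(\Gamma_n,K)}{[\Gamma:\Gamma_n]}\longrightarrow0
\quad\text{and}\quad
\frac{\log|H_j(\Gamma_n,\Z)_\tors|}{[\Gamma:\Gamma_n]}\longrightarrow0 .
\end{equation}
\end{introth}

This recovers Theorems 11.4, D and I of \cite{ABFG}. For Artin groups and residual chains, the torsion growth is computed exactly in \cite{OS}.

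\subsection{Structure of the argument}\label{S:structure}

For a finite set $X$, give $\Z[X]$ the $\ell^1$-norm. The operator norm $\|a\|$ of an integer matrix is then the largest $\ell^1$-norm of a column. We write $\rk a$ for the rank over $\Q$.

Fix a group $\Gamma$, a sequence of finite index subgroups $\Gamma_n$, and real numbers $T_n\ge2$. Put $X_n=\Gamma/\Gamma_n$. The constants implied by $O(\cdot)$ are independent of $n$.

\begin{definitionintro}[The coefficient ring]
A sequence $(a_n)$ of integer matrices is \defin{tame} if $\|a_n\|\le T_n^{O(1)}$. It is \defin{negligible} if it is tame and $\rk a_n=O(|X_n|/T_n)$. The tame sequences in $\prod_n\operatorname{End}_\Z(\Z[X_n])$ form a ring $\mathcal R$, and the negligible ones form a two-sided ideal $\mathcal I$ of $\mathcal R$. We set
\[
\A=\mathcal R/\mathcal I .
\]
\end{definitionintro}

Permutation matrices have norm $1$, so the actions on the sets $X_n$ give ring homomorphisms $\Z\Gamma\to\mathcal R\to\A$. Left multiplication makes $\A$ a $\Gamma$-module.

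\begin{introth}\label{TD}
Suppose that $\Gamma$ is of type $FP_{\alpha+1}$ and that $H_j(\Gamma,\A)=0$ for all $j\le\alpha$. Then, for all $j\le\alpha$,
\begin{equation}\label{E:main}
\frac{\dim_K H_j(\Gamma_n,K)}{[\Gamma:\Gamma_n]}=O\Big(\frac1{T_n}\Big)
\quad\text{and}\quad
\frac{\log|H_j(\Gamma_n,\Z)_\tors|}{[\Gamma:\Gamma_n]}=O\Big(\frac{\log T_n}{T_n}\Big).
\end{equation}
\end{introth}

We prove this in Section~\ref{S:torsion}, and explain in Section~\ref{S:acyclic} how to check the hypothesis. If $z\in\Gamma$ has infinite order and few cycles on $X_n$, then $1-z$ is invertible in $\A$, so $H_*(\langle z\rangle,\A)=0$. These groups are zero, and not merely small. The vanishing therefore passes through spectral sequences without any estimate: first to stabilizers in which $\langle z\rangle$ is subnormal, and then to $\Gamma$. The action need not be cocompact, and the stabilizers need no finiteness property. Sections~\ref{S:SL}--\ref{S:Farber} contain the three applications, and are independent of each other.

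Several ingredients are borrowed. The choice of complexes and of normal subgroups in their stabilizers comes from \cite{ABFG}. So do the balance between rank $1/T$ and norm $T^{O(1)}$ and the cutting of cycles into arcs, which have a degree one ancestor in \cite{AGN}. Lemma~\ref{L:torsion} rests on Gabber's inequality \cite{Soule} and on the principle that a retraction suffices for upper bounds, used in \cite{Sauer,LLMSU,CEP}. Rings of matrix sequences over a field, modulo those of small rank, appear in work of Elek and Szab\'o \cite{ES}. The pattern of Proposition~\ref{P:boot} is classical for $\ell^2$-Betti numbers, see \cite{CG}. What we add is the ring $\A$, Theorem~\ref{TD}, and the resulting proofs.

Our method produces no classifying spaces. The statements of \cite{ABFG} about rebuildings themselves (Theorems E--H and 8.1 there) are thus bypassed rather than reproved. No result of \cite{ABFG,OS,LLMSU} is used.

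\subsection{A question}

It is conjectured that for irreducible higher rank lattices \eqref{E:vanish} holds in all degrees below the real rank \cite{CEP}. See \cite{Slutsky} for degree one. This suggests the following.

\begin{question}
Let $(\Gamma_n)$ be a Farber sequence in a cocompact lattice $\Gamma$ of a simple Lie group of real rank $r$. If $T_n\to\infty$ slowly enough, is $H_j(\Gamma,\A)=0$ for all $j<r$?
\end{question}

\section{Bounding torsion (Proof of Theorem \ref{TD})}\label{S:torsion}

Every integer matrix $a$ satisfies Gabber's inequality
\begin{equation}\label{E:Gabber}
|(\coker a)_\tors|\le\max(1,\|a\|)^{\rk a}.
\end{equation}
Indeed, by the Smith normal form, the left side is the greatest common divisor of the minors of size $\rk a$. One of these is non-zero, and its absolute value is at most the product of the $\ell^1$-norms of its columns.

\begin{lemma}\label{L:torsion}
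Let $(C,\p)$ be a chain complex of free abelian groups, with finite bases in degrees $\le j+1$. Let $h_{j-1}\colon C_{j-1}\to C_j$ and $h_j\colon C_j\to C_{j+1}$ be any homomorphisms, and put $f=1-\p_{j+1}h_j-h_{j-1}\p_j$. Then
\[
\dim_K H_j(C\otimes K)\le\rk f
\quad\text{and}\quad
|H_j(C)_\tors|\le\max(1,\|f\p_{j+1}\|)^{\rk f}.
\]
\end{lemma}

\begin{proof}
Over $\Z$ or over $K$, every $j$-cycle $x$ is homologous to $fx=x-\p h_jx$. So every class in $H_j(C\otimes K)$ is represented in the image of $f\otimes K$, which has dimension at most $\rk f$.

The rule $x\mapsto fx$ defines a homomorphism $H_j(C)\to\coker(f\p_{j+1})$. It is injective: if $fx=f\p y$, then the cycle $x-\p y$ is homologous to $f(x-\p y)=0$. Now apply \eqref{E:Gabber} to $f\p_{j+1}$, whose rank is at most $\rk f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TD}]
Choose a resolution of $\Z$ by free right $\Z\Gamma$-modules that has finite rank $r_j$ in each degree $j\le\alpha+1$. In these degrees the differentials $\p_j$ are matrices over $\Z\Gamma$, acting on columns from the left. For any left $\Gamma$-module $M$, the complex $(M^{r_j},\p_j)$ computes $H_j(\Gamma,M)$ for $j\le\alpha$.

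By hypothesis the complex $(\A^{r_j},\p_j)$ is exact in degrees $\le\alpha$. Hence there are matrices $h_0,\dots,h_\alpha$ over $\A$ such that
\begin{equation}\label{E:contraction}
\p_{j+1}h_j+h_{j-1}\p_j=1\qquad(0\le j\le\alpha),
\end{equation}
where $\p_0=0$ and $h_{-1}=0$. Indeed, the identity in degree $j-1$ shows that the columns of $1-h_{j-1}\p_j$ are cycles. Preimages of these columns under $\p_{j+1}$ form the columns of $h_j$.

Lift the finitely many entries of the $h_j$ to $\mathcal R$. By \eqref{E:contraction}, the matrix $f=1-\p_{j+1}h_j-h_{j-1}\p_j$ then has entries in $\mathcal I$. The rank and the norm of a block matrix are at most the sums of those of its blocks. So the $n$-th component $f_n$ of $f$, which is an endomorphism of $\Z[X_n]^{r_j}$, satisfies
\[
\rk f_n=O(|X_n|/T_n)\quad\text{and}\quad\|f_n\p_{j+1}\|\le T_n^{O(1)}.
\]
By Shapiro's lemma, the complex $(\Z[X_n]^{r_j},\p_j)$ computes $H_j(\Gamma_n,\Z)$, and its tensor product with $K$ computes $H_j(\Gamma_n,K)$. Lemma~\ref{L:torsion} gives \eqref{E:main}.
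\end{proof}

\section{Acyclic subgroups}\label{S:acyclic}

We keep the notation of \S\ref{S:structure}. Call a subgroup $U\le\Gamma$ \defin{$\A$-acyclic} if $H_q(U,\A)=0$ for all $q\ge0$.

\subsection{Actions on posets}

We identify a poset with its order complex, whose simplices are the finite non-empty chains. Actions preserve the order, so the stabilizer of a simplex fixes it pointwise.

\begin{proposition}\label{P:boot}
Let $\Gamma$ be of type $FP_{\alpha+1}$ and act on an $(\alpha-1)$-acyclic poset $\Omega$. If the stabilizer of each simplex has an $\A$-acyclic subnormal subgroup, then \eqref{E:main} holds for all $j\le\alpha$.
\end{proposition}

\begin{proof}
If $U$ is $\A$-acyclic and normal in $V\le\Gamma$, then $V$ is $\A$-acyclic, by the Hochschild--Serre spectral sequence $H_p(V/U,H_q(U,\A))\Rightarrow H_{p+q}(V,\A)$. So every stabilizer $\Gamma_\sigma$ is $\A$-acyclic.

By Theorem~\ref{TD} it suffices to show that $H_j(\Gamma,\A)=0$ for $j\le\alpha$. As $H_0(\Gamma,\A)$ is a quotient of $H_0(\Gamma_\sigma,\A)$, we may assume $\alpha\ge1$. Two spectral sequences converge to the equivariant homology $H^\Gamma_*(\Omega,\A)$ \cite[VII.7]{Brown}:
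\[
{}'E^1_{pq}=\bigoplus_{\sigma}H_q(\Gamma_\sigma,\A)
\quad\text{and}\quad
E^2_{pq}=H_p(\Gamma,H_q(\Omega,\A)),
\]
where $\sigma$ runs over orbit representatives of $p$-simplices. The first shows that $H^\Gamma_*(\Omega,\A)=0$. In the second, the rows $0<q<\alpha$ vanish. So for $j\le\alpha$ the term $E^2_{j0}=H_j(\Gamma,\A)$ equals $E^\infty_{j0}=0$.
\end{proof}

On two occasions we shall discard vertices whose stabilizers are too small.

\begin{lemma}\label{L:delete}
Let $\Omega$ be a $k$-acyclic simplicial complex. Let $\Omega'$ be obtained by deleting the open stars of a set of pairwise non-adjacent vertices with $k$-acyclic links. Then $\Omega'$ is $k$-acyclic.
\end{lemma}

\begin{proof}
By excision, $H_i(\Omega,\Omega')=\bigoplus_v\widetilde H_{i-1}(\operatorname{link}v)=0$ for $i\le k+1$, where $v$ runs over the deleted vertices. Conclude by the exact sequence of the pair.
\end{proof}

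\subsection{Cyclic groups}

Let $z$ be a permutation of a finite set $Y$, and mark at least one point in each of its cycles. For $y\in Y$ let $k(y)$ be the least $k\ge0$ such that $z^ky$ is marked. Define an endomorphism $u$ of $\Z[Y]$ by $uy=\sum_{0\le i<k(y)}z^iy$. Then $\|u\|=\max_yk(y)$, and telescoping gives
\begin{equation}\label{E:u}
(1-z)uy=y-z^{k(y)}y\quad\text{for all }y,
\qquad
u(1-z)y=y\quad\text{for unmarked }y.
\end{equation}

\begin{lemma}\label{L:cyclic}
If $z\in\Gamma$ has infinite order and has $O(|X_n|/T_n)$ cycles on $X_n$, then $\langle z\rangle$ is $\A$-acyclic.
\end{lemma}

\begin{proof}
Go once around each cycle of $z$ on $X_n$, marking the starting point and every $\lceil T_n\rceil$-th point after it. This uses $O(|X_n|/T_n)$ marks, and the resulting operator $u_n$ has norm at most $T_n$. By \eqref{E:u}, the image of $1-(1-z)u_n$ lies in the span of the marked points, and $1-u_n(1-z)$ kills the unmarked points. Both sequences are thus negligible, so $1-z$ is invertible in $\A$. The homology $H_*(\langle z\rangle,\A)$ is that of the two-term complex $1-z\colon\A\to\A$, so it vanishes.
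\end{proof}

\subsection{Nilpotent groups}

The next lemma is needed only for the exponents in Section~\ref{S:arith}.

\begin{lemma}\label{L:nilpotent}
Let $U\le\Gamma$ be finitely generated, torsion-free and nilpotent. If $U$ has $O(|X_n|/T_n)$ orbits on $X_n$, all of size at most $T_n^{O(1)}$, then $U$ is $\A$-acyclic.
\end{lemma}

\begin{proof}
For a sequence $Y=(Y_n)$ of finite sets, let $\A(Y)$ be the group of tame sequences of homomorphisms $\Z[X_n]\to\Z[Y_n]$, modulo the negligible ones. Thus $\A=\A((X_n))$. A tame sequence of maps $\Z[Y_n]\to\Z[Y'_n]$ induces a map $\A(Y)\to\A(Y')$ by composition. We prove the following by induction on the Hirsch length.

\smallskip
\emph{If a finitely generated torsion-free nilpotent group $U$ acts on each $Y_n$ with $O(|X_n|/T_n)$ orbits, all of size at most $T_n^{O(1)}$, then $H_*(U,\A(Y))=0$.}
\smallskip

If $U$ is trivial, then $|Y_n|=O(|X_n|/T_n)$, so $\A(Y)=0$. Otherwise let $z$ belong to a basis of the centre of $U$. The quotient of $U$ by its centre is torsion-free, and hence so is $U/\langle z\rangle$. Put $\overline Y_n=\langle z\rangle\backslash Y_n$, and consider the complex of $U$-modules
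\begin{equation}\label{E:four}
0\longrightarrow\Z[\overline Y_n]\xrightarrow{\ \nu\ }\Z[Y_n]\xrightarrow{1-z}\Z[Y_n]\xrightarrow{\ \pi\ }\Z[\overline Y_n]\longrightarrow0 ,
\end{equation}
where $\pi$ is the projection and $\nu$ sends a cycle of $z$ to the sum of its points. Mark exactly one point in each cycle. Let $s\colon\Z[\overline Y_n]\to\Z[Y_n]$ send a cycle to its marked point, and let $s^\top$ be the transpose of $s$. For marked $y$ we have $u(1-z)y=y-\nu\pi y$. Together with \eqref{E:u} this gives
\[
s^\top\nu=1,\qquad u(1-z)+\nu s^\top=1,\qquad(1-z)u+s\pi=1,\qquad\pi s=1 .
\]
The cycles have length at most $T_n^{O(1)}$, so all these maps are tame. This contraction of \eqref{E:four} therefore induces a contraction of
\[
0\longrightarrow\A(\overline Y)\longrightarrow\A(Y)\xrightarrow{1-z}\A(Y)\longrightarrow\A(\overline Y)\longrightarrow0 ,
\]
which is thus an exact sequence of $U$-modules. As $z$ is central, it follows that the $U/\langle z\rangle$-module $H_q(\langle z\rangle,\A(Y))$ is $\A(\overline Y)$ for $q=0,1$, and is zero for $q>1$. The orbits of $U/\langle z\rangle$ on $\overline Y_n$ are the images of the orbits of $U$ on $Y_n$, so $H_*(U/\langle z\rangle,\A(\overline Y))=0$ by induction. The Hochschild--Serre spectral sequence completes the proof.
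\end{proof}

\section{Finite index subgroups of \texorpdfstring{$\SL_d(\Z)$}{SL(d,Z)} (Proof of Theorem \ref{TA})}\label{S:SL}

In this section and the following ones we use two classical facts about a connected reductive $\Q$-group of semi-simple $\Q$-rank $r\ge1$.
\begin{itemize}
\item Its poset of proper rational parabolic subgroups (the Tits building) is $(r-2)$-acyclic. This is the Solomon--Tits theorem \cite{Solomon}.
\item Its arithmetic subgroups are of type $FP_\infty$ \cite{BS}.
\end{itemize}

Let $\Gamma=\SL_d(\Z)$ with $d\ge3$. For $p\ne q$ let $e_{pq}$ be the elementary matrix with entry $1$ in position $(p,q)$. We must show that $e_{1d}$ has few cycles on any large transitive $\Gamma$-set. At the corresponding point, \cite{ABFG} appeals to the Stuck--Zimmer theorem through \cite{7s}, where much more general bounds on fixed points can be found. We use Poincar\'e recurrence and the following classical fact.
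\begin{equation}\label{E:Tits}
\text{For $m\ge1$, the subgroup generated by all the $e_{pq}^m$ contains $\Gamma(m^2)$.}
\end{equation}
Indeed, by Tits \cite{Tits} this subgroup contains the normal closure in $\Gamma$ of the $e_{pq}^{m^2}$ (see also \cite{Nica}), and by Mennicke \cite{Mennicke} that normal closure is $\Gamma(m^2)$.

\begin{lemma}\label{L:cycles}
On any finite transitive $\Gamma$-set $X$, the matrix $e_{1d}$ has at most $8d^2|X|^{1-\varepsilon}$ cycles, where $\varepsilon=1/(54d^4)$.
\end{lemma}

\begin{proof}
For an integer $t\ge1$, let $F_{pq}(t)$ be the union of the cycles of $e_{pq}$ of length at most $t$. We claim that for distinct off-diagonal positions $(p,q)$ and $(p',q')$ in the same row or column,
\begin{equation}\label{E:step}
|F_{pq}(t)\setminus F_{p'q'}(t^3)|\le|X|/t .
\end{equation}
Put $g=e_{qq'}$ if $p=p'$, and $g=e_{p'p}^{-1}$ if $q=q'$. In both cases
\[
e_{pq}^{-k}\,g^{-s}e_{pq}^{k}\,g^{s}=e_{p'q'}^{ks}\qquad(k,s\in\Z).
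\]
Suppose that $x$ and $g^sx$ both lie in $F_{pq}(t)$ for some $1\le s\le t$. Then some $e_{pq}^k$ with $1\le k\le t^2$ fixes both points, so $e_{p'q'}^{ks}$ fixes $x$, and $x\in F_{p'q'}(t^3)$. Hence the set $B=F_{pq}(t)\setminus F_{p'q'}(t^3)$ has pairwise disjoint translates $B,gB,\dots,g^tB$. This proves \eqref{E:step}.

As $d\ge3$, any two off-diagonal positions are joined by at most three such steps. Three are needed only for transposed positions, where one takes $(p,q),(p,l),(q,l),(q,p)$ with $l\ne p,q$. Therefore
\begin{equation}\label{E:three}
|F_{1d}(t)\setminus F_{pq}(t^{27})|\le3|X|/t\qquad\text{for all }p\ne q.
\end{equation}

Take $t=\lfloor|X|^\varepsilon\rfloor\ge|X|^\varepsilon/2$. The lemma is trivial if $t=1$, so assume $t\ge2$. Suppose that a point lies in all the sets $F_{pq}(t^{27})$. It is then fixed by all the $e_{pq}^m$, where $m<t^{27d^2}$ is the product of its $d(d-1)$ cycle lengths. By \eqref{E:Tits} and transitivity,
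\[
|X|\le[\Gamma:\Gamma(m^2)]\le m^{2d^2}<t^{54d^4}\le|X|,
\]
which is absurd. So there is no such point, and \eqref{E:three} gives $|F_{1d}(t)|\le3d^2|X|/t$. At most $|X|/t$ cycles of $e_{1d}$ lie outside $F_{1d}(t)$. The total is at most $4d^2|X|/t\le8d^2|X|^{1-\varepsilon}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TA}]
Being finitely generated, $\Gamma$ has finitely many subgroups of each finite index. So the last assertion follows from the bounds, and we may list all proper finite index subgroups in one sequence $(\Gamma_n)$. Put $T_n=2[\Gamma:\Gamma_n]^\varepsilon$. By Lemmas~\ref{L:cycles} and~\ref{L:cyclic}, every conjugate of $\langle e_{1d}\rangle$ is $\A$-acyclic.

Let $\Omega$ be the poset of proper non-zero subspaces of $\Q^d$. Its barycentric subdivision is the Tits building, so it is $(d-3)$-acyclic. A simplex of $\Omega$ is a flag, and some element of $\Gamma$ carries it to a standard flag, whose stabilizer $P$ is block upper triangular. If the first block has size $k$, then
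\[
\langle e_{1d}\rangle\ \trianglelefteq\ \begin{pmatrix}1_k&*\\0&1_{d-k}\end{pmatrix}\ \trianglelefteq\ P,
\]
the middle group being abelian. Proposition~\ref{P:boot} with $\alpha=d-2$ gives the bounds.
\end{proof}

\section{Principal congruence subgroups (Proof of Theorem \ref{TB})}\label{S:arith}

Let $\mathbf G\subseteq\GL_\ell$ be a connected semi-simple $\Q$-group of $\Q$-rank $r\ge1$. Put $\Gamma=\mathbf G(\Q)\cap\GL_\ell(\Z)$, and let $\Gamma(N)\le\Gamma$ be the kernel of reduction modulo $N$. For a rational parabolic subgroup $\mathbf P$, let $\mathbf U_{\mathbf P}$ be its unipotent radical, and let $\rho(\mathbf P)$ be the semi-simple $\Q$-rank of $\mathbf P/\mathbf U_{\mathbf P}$. The function $\rho$ is strictly increasing for inclusion, and $\rho(\mathbf G)=r$.

\begin{theorem}\label{T:arith}
Let $0\le j\le r-1$ and $m_j=\min\{\dim\mathbf U_{\mathbf P}:\rho(\mathbf P)\le j\}$. Then the two bounds of Theorem~\ref{TB} hold for all $N\ge2$, with a constant depending only on $\mathbf G\subseteq\GL_\ell$.
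\end{theorem}

The number $m_j$ is at least the least dimension of the unipotent radical of a proper parabolic subgroup. With the standard estimate $[\Gamma:\Gamma(N)]=O(N^{\dim\mathbf G})$, the theorem thus contains \cite[Theorem 11.1]{ABFG}.

\begin{proof}
Form the ring $\A$ with $X_N=\Gamma/\Gamma(N)$ and $T_N=N^{m_j}$, for $N\ge2$.

\smallskip\noindent\textbf{Step 1. The poset.}
For $0\le k\le r-1$, let $\Omega_k$ be the poset of rational parabolic subgroups with $\rho\le k$. We show by downward induction that $\Omega_k$ is $(k-1)$-acyclic. For $k=r-1$ this is the Solomon--Tits theorem. For $k\ge1$, one passes from $\Omega_k$ to $\Omega_{k-1}$ by deleting the pairwise non-adjacent vertices $\mathbf P$ with $\rho(\mathbf P)=k$. The link of such a vertex is the Tits building of $\mathbf P/\mathbf U_{\mathbf P}$, which is $(k-2)$-acyclic. By Lemma~\ref{L:delete}, $\Omega_{k-1}$ is $(k-2)$-acyclic.

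Let $\Gamma$ act on $\Omega_j$ by conjugation. Parabolic subgroups are self-normalizing, so a chain with smallest member $\mathbf P$ has stabilizer $\Gamma\cap\mathbf P$. This group has the normal subgroup $U=\Gamma\cap\mathbf U_{\mathbf P}$. By Proposition~\ref{P:boot} with $\alpha=j$, it remains to show that $U$ is $\A$-acyclic.

\smallskip\noindent\textbf{Step 2. Counting orbits.}
As a unipotent subgroup of $\GL_\ell(\Z)$, the group $U$ is finitely generated, torsion-free and nilpotent. Each of its orbits on $X_N$ has the size of the image of $U$ in $\GL_\ell(\Z/N\Z)$, which is at most $N^{\ell^2}$.

For a lower bound, let $L$ be the group of integer matrices in the Lie algebra of $\mathbf U_{\mathbf P}$. It is a direct summand of $M_\ell(\Z)$ of rank $m=\dim\mathbf U_{\mathbf P}\ge m_j$. Put $D=\ell!$. For $x\in L$ the matrix $g=\exp(Dx)$ is integral, so it lies in $U$, and
\[
D^2x=D\log g=\sum_{k=1}^{\ell-1}(-1)^{k-1}\frac Dk\,(g-1)^k .
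\]
The coefficients are integers, so $g$ modulo $N$ determines $D^2x$ modulo $N$. The latter takes at least $(N/D^2)^m$ values as $x$ runs over $L$. Hence every orbit has at least $D^{-2m}T_N$ points, and Lemma~\ref{L:nilpotent} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TB}]
For $\mathbf G=\SL_d$ we have $r=d-1$. A parabolic subgroup with blocks of sizes $d_i$ has $\rho=\sum_i(d_i-1)$. If $\rho\le j$, then each $d_i\le j+1$, and
\[
\dim\mathbf U_{\mathbf P}=\binom d2-\sum_i\frac{(d_i-1)d_i}{2}\ \ge\ \binom d2-\frac{j(j+1)}2=(d-1)+\dots+(j+1).
\]
Now apply Theorem~\ref{T:arith}.
\end{proof}

\section{Farber sequences (Proof of Theorem \ref{TC})}\label{S:Farber}

\begin{theorem}\label{T:Farber}
Let $\Gamma$ be of type $FP_{\alpha+1}$ and act on an $(\alpha-1)$-acyclic poset. Suppose that the stabilizer of each simplex has an infinite cyclic subnormal subgroup. Then \eqref{E:vanish} holds for every Farber sequence and every $j\le\alpha$.
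\end{theorem}

\begin{proof}
The group $\Gamma$ is finitely generated, so we can list its elements of infinite order as $z_1,z_2,\dots$. Let $\delta_{i,n}\in(0,1]$ be the number of cycles of $z_i$ on $X_n$, divided by $|X_n|$. For every $k\ge1$,
\[
\delta_{i,n}\le\frac1k+\sum_{s=1}^k\frac{|\{x\in X_n:z_i^sx=x\}|}{|X_n|}.
\]
So the Farber condition gives $\delta_{i,n}\to0$ as $n\to\infty$. Define $T_n\ge2$ by $2/T_n=\sum_{i\ge1}2^{-i}\delta_{i,n}$. Then $T_n\to\infty$ by dominated convergence, and $\delta_{i,n}\le2^{i+1}/T_n$. By Lemma~\ref{L:cyclic}, every infinite cyclic subgroup of $\Gamma$ is $\A$-acyclic. Proposition~\ref{P:boot} gives \eqref{E:main}, and hence \eqref{E:vanish}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TC}]
We check the hypotheses of Theorem~\ref{T:Farber} in each case.

\smallskip
(1) Take the poset of proper rational parabolic subgroups. The stabilizer of a chain with smallest member $\mathbf P$ is $\Gamma\cap\mathbf P$. Its intersection with the unipotent radical of $\mathbf P$ is a non-trivial torsion-free nilpotent normal subgroup. Any non-trivial central element of that subgroup generates an infinite cyclic subnormal subgroup of $\Gamma\cap\mathbf P$.

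\smallskip
(2) Mapping class groups are of type $FP_\infty$ \cite[Theorem 5.4.A]{Ivanov}. Take the poset of multicurves, that is, of simplices of the curve complex. It is non-empty, which is all we need when $\alpha=0$. For $\alpha\ge1$ it has the homotopy type of a wedge of $\alpha$-spheres \cite[Theorem 3.5]{Harer}. Given a chain of multicurves, the Dehn twists about the components of the smallest one generate a non-trivial free abelian normal subgroup of the stabilizer. Any one of these twists generates the required subgroup.

\smallskip
(3) For a set $J$ of standard generators, let $\Gamma_J$ be the subgroup they generate. Call $J$ spherical if the associated Coxeter group is finite. The nerve is the simplicial complex of non-empty spherical sets. Under the $K(\pi,1)$ conjecture, the poset of cosets $\gamma\Gamma_J$ with $J$ spherical is contractible \cite{CD1}, and $\Gamma$ has a finite classifying space \cite{CD2}. The vertices with $J=\emptyset$ are pairwise non-adjacent, and the link of each is the barycentric subdivision of the nerve. By Lemma~\ref{L:delete}, deleting them leaves an $(\alpha-1)$-acyclic poset. Its simplex stabilizers are conjugates of the groups $\Gamma_J$ with $J$ non-empty and spherical. These are Artin groups of spherical type (see \cite{CD1}), and each has a central element of infinite order \cite{BrS}.
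\end{proof}

\end{document}
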